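\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.8cm,right=2.8cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PR}{\mathrm{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\FZ}{\mathrm{F}_2\times\Z}
\newcommand{\Cc}{C_{\mathrm{cor}}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ad}{ad}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fait}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{obs}[prop]{Observation}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
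\numberwithin{equation}{section}

\title{The two obstructions to isolated simplices\\ in convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a convex cocompact group of projective transformations, for instance the fundamental group of a compact convex projective manifold, is hyperbolic relative to virtually abelian subgroups if and only if it contains neither $\FZ$ nor a higher-rank uniform lattice. Thus, in every dimension, these two kinds of subgroups are the only obstructions to the maximal simplices being isolated and periodic, as they are in Benoist's description of divisible convex sets of dimension three.
\end{abstract}

\section{Introduction}

Let $V$ be a finite-dimensional real vector space. A \emph{convex projective manifold} is the quotient $M=\Omega/\Gamma$ of a properly convex open set $\Omega\subset\PR(V)$ by a torsion-free discrete group $\Gamma\subset\PGL(V)$. The role of flats in this geometry is played by the \emph{properly embedded simplices}, that is, the open projective simplices of $\Omega$ whose boundary lies in $\partial\Omega$.

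Suppose that $M$ is compact. Benoist \cite{CD1} proved that $\Gamma$ is word hyperbolic exactly when $\Omega$ is strictly convex, or equivalently contains no properly embedded triangle. In dimension $3$ he also settled the remaining case \cite{CD4}: if $\Omega$ is irreducible, then its triangles form a locally finite family, each of them is periodic, and they account for all the segments of $\partial\Omega$. The group $\Gamma$ is then hyperbolic relative to their stabilisers. Blayac \cite[\S1.1]{Bla}, whose proof of topological mixing for the geodesic flow is designed to avoid this description, asked for a generalisation of it to arbitrary dimension. Danciger--Gu\'eritaud--Kassel \cite[Question A.2]{DGK} had asked under what conditions a convex cocompact group is hyperbolic relative to virtually abelian subgroups.

Islam--Zimmer \cite[Th.\,1.7 \& 1.8]{IZ} showed that this relative hyperbolicity is equivalent to the isolation of the maximal simplices, and that much of Benoist's picture follows from it. Isolation itself has been established under restrictions on dimensions: by Bobb \cite{Bobb} for simplices of codimension one, and by Islam--Zimmer \cite{IZ2} when all boundary faces have dimension at most one. It fails in the symmetric domains of higher rank. It also fails in the examples of Blayac--Viaggi \cite{BV}, in dimension at least $4$, whose groups contain the product $\FZ$ of a non-abelian free group with $\Z$.

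We show here that there is no other cause of failure.

\subsection{Main result}

Let $\Gamma\subset\PGL(V)$ be an infinite discrete group preserving a properly convex open set $\Omega$. Its \emph{full orbital limit set} $\Lambda\subset\partial\Omega$ consists of the accumulation points of all $\Gamma$-orbits of $\Omega$, and the \emph{convex core} is the convex hull of $\Lambda$ in $\Omega$. Following \cite{DGK}, the action is \emph{convex cocompact} if the core is non-empty and has compact quotient. This includes the case where $\Omega/\Gamma$ is compact. A properly embedded simplex is \emph{maximal} if it is maximal for inclusion.

\begin{thm}\label{main}
Let $\Gamma\subset\PGL(V)$ act convex cocompactly on a properly convex open set $\Omega$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ is hyperbolic relative to a (possibly empty) collection of virtually abelian subgroups of rank at least two;
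\item the maximal properly embedded simplices of dimension at least two of the convex core form a locally finite family;
\item $\Gamma$ has no subgroup isomorphic to $\FZ$, and no subgroup isomorphic to a uniform lattice of the adjoint group with Lie algebra $\mathfrak{sl}_N(\R)$, $\mathfrak{sl}_N(\mathbb C)$, $\mathfrak{sl}_N(\mathbb H)$ (where $N\geq3$) or $\mathfrak e_{6(-26)}$.
\end{enumerate}
\end{thm}

The equivalence of 1 and 2 is \cite[Th.\,1.7]{IZ}, and it is standard that 1 implies 3. Our contribution is that 3 implies 2. No assumption is made on the dimension of $\Omega$, of its faces or of its simplices, and $\Gamma$ need not be irreducible.

The Lie groups in the list are the automorphism groups of the irreducible symmetric domains of higher rank. Neither obstruction can be omitted: the examples of \cite{BV} in dimension $4$ contain no such lattice, while the lattices of $\mathrm{SL}_3(\R)$ which come from division algebras do not contain $\FZ$.

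\subsection{Benoist's description in higher dimensions}

Together with \cite[Th.\,1.8]{IZ}, Theorem~\ref{main} gives the following.

\begin{cor}\label{description}
Let $M=\Omega/\Gamma$ be a compact convex projective manifold whose fundamental group satisfies condition 3 of Theorem~\ref{main}. Then the maximal properly embedded simplices of dimension at least two fall into finitely many orbits, and have pairwise disjoint boundaries. Each has a virtually abelian stabiliser which acts cocompactly on it. Every non-trivial segment and every non-smooth point of $\partial\Omega$ lies in the boundary of one of them.
\end{cor}

The lattices of Theorem~\ref{main} have virtual cohomological dimension at least $5$. In dimension $4$, the conclusion of Corollary~\ref{description} therefore holds as soon as $\pi_1(M)$ does not contain $\FZ$. Both kinds of subgroups contain $\Z^2$, so the theorem also includes, as the case of an empty peripheral collection, the statement that a convex cocompact group without $\Z^2$ is word hyperbolic.

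One may compare with Zimmer's rank rigidity theorem \cite{Zim}, by which an irreducible compact convex projective manifold is locally symmetric if each of its straight geodesics lies in a properly embedded triangle. In Theorem~\ref{main} a single accumulation of maximal simplices suffices to produce a lattice, unless $\Gamma$ contains $\FZ$. For $\mathrm{CAT}(0)$ $2$-complexes, Wise's flat triplane theorem \cite[Th.\,5.4]{Hru} says that non-isolated flats must branch. Here we pass from branching to a subgroup.

\subsection{Strategy of proof}

We argue by descending induction on the dimension $r$ of the simplices. If the maximal $r$-simplices are not isolated, then some $r$-simplex has an edge which is a chord of a strictly convex set. We then study \emph{bouquets}: properly embedded convex hulls of $r$ strictly convex sets, the petals, which meet at one point. The key step (Proposition~\ref{constancy}) is that nearby bouquets of maximal dimension have the same supporting hyperplanes. The stabiliser in $\Gamma$ of this family of hyperplanes is therefore large. If it preserves a face, it yields $\FZ$. If not, we show that the petals can be taken to be ellipsoids, that the family of hyperplanes is algebraic, and that its stabiliser is a lattice.

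The idea of closing up a higher-rank object chosen to be maximal goes back to Bangert--Schroeder \cite{BS}, for analytic Riemannian manifolds. Our rescaling arguments are in the tradition of Benz\'ecri \cite{Bz}. Lemma~\ref{trap} is a variant of arguments of \cite{HK,IZ}, and the passage to a half-space in Lemma~\ref{stick} follows the pattern of \cite{BL} and of Wise's theorem.

\paragraph{Organisation of the paper} Section~\ref{s:reminders} contains notation and rescaling lemmas. In Section~\ref{s:induction} we set up the induction. Bouquets are introduced in Section~\ref{s:bouquets}, and their supporting hyperplanes are compared in Section~\ref{s:constancy}. We construct the lattice in Section~\ref{s:lattice}, and prove Theorem~\ref{main} in Section~\ref{s:proof}.

\section{Reminders and basic facts}\label{s:reminders}

\subsection{Cones, faces and sections}

Throughout, $\Gamma$ acts convex cocompactly on $\Omega$.

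\begin{fait}[{\cite[Th.\,1.16 \& \S4]{DGK}}]\label{DGKfact}
The group $\Gamma$ is finitely generated and has no non-trivial unipotent element. The set $\Lambda$ is closed, and it is the set of accumulation points in $\partial\Omega$ of the core, and of any uniform neighbourhood of the core for the Hilbert metric. These neighbourhoods are convex.
\end{fait}

We make two reductions, which change neither the core nor its properly embedded simplices. First, by Selberg's lemma we assume that $\Gamma$ is torsion-free. Second, we replace $\Omega$ by the open $1$-neighbourhood of the core. Then
\begin{equation}\label{bisat}
\text{a supporting hyperplane of $\Omega$ which meets $\Lambda$ meets $\partial\Omega$ only inside $\Lambda$.}
\end{equation}
Indeed, otherwise the original domain contains a straight ray at constant distance $1$ from the core. A limit of translates of this ray is a line at distance $1$ from the core with both endpoints in $\Lambda$, which is absurd.

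We write $\R_+=(0,\infty)$. By a \emph{cone} we mean a convex cone $E$ which is open in its span and whose closure contains no line. Its dimension is that of its span, and $E^*$ is the open dual cone. Let $C\subset V$ be a cone over $\Omega$, and let $\Cc\subset C$ lie over the core. Let $G\subset\GL(V)$ be the group of lifts of elements of $\Gamma$ which preserve $C$. It acts properly on $C$ and cocompactly on $\Cc$.

We write $x\leq y$ if $y-x\in\ov C$. The \emph{face} $F(x)$ of $x\in\ov C\smallsetminus\{0\}$ is the cone of those $y$ with $\epsilon x\leq y\leq x/\epsilon$ for some $\epsilon>0$. We also set
\[N(x)=\{f\in\ov{C^*}:f(x)=0\}.\]
The Hilbert metric is $d(x,y)=\frac12\log\inf\{ab: a,b>0,\ x\leq ay,\ y\leq bx\}$. If two sequences of $C$ stay at bounded distance and converge projectively, then their limits have the same face. Hence, if $D\subset C$ lies in a bounded neighbourhood of a cone $D'\subset C$, then every face which meets $\ov D$ meets $\ov{D'}$.

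Points and faces of $\partial C$ lying over $\Lambda$ are called \emph{ideal}. By \eqref{bisat}, a boundary point which shares a supporting hyperplane with an ideal point is ideal. We use this without further comment.

A \emph{section} is a non-empty intersection of $C$ with a linear subspace, which is contained in $\Cc$. A \emph{$k$-simplex} is a section $\R_+v_0\oplus\dots\oplus\R_+v_k$, and $(v_0,\dots,v_k)$ is then a \emph{frame}. By the Hahn--Banach theorem a frame has \emph{dual functionals} $f_0,\dots,f_k\in\ov{C^*}$, with $f_i(v_j)=\delta_{ij}$.

If a face $F$ meets the closure of a simplex $\Delta$, we denote by $c_\Delta(F)$ the number of dual functionals of $\Delta$ which vanish on $F$. Then $F$ is the face of the sum of the remaining vertices. Thus, if $\ov{F_1}\subsetneq\dots\subsetneq\ov{F_m}\subsetneq\ov C$ and each $F_i$ meets $\ov\Delta$, then
\begin{equation}\label{chain}
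c_\Delta(F_1)\geq m.
\end{equation}

\begin{obs}\label{proper}
Let $K$ be a cone and $\iota:\Span K\to V$ a linear map with $\iota(K)\subset C$ and $\iota(\partial K)\subset\partial C$. Then $\iota^{-1}(C)=K$ by connectedness, and $\iota$ is injective since $K$ contains no line.
\end{obs}

\subsection{Rescaling}

A \emph{limit} of a cone $E$ is a cone of the same dimension which is a limit of linear copies of $E$, for the Hausdorff topology on projectivised closures. A limit of limits is a limit. We call a cone of dimension at least $2$ \emph{hyperbolic} if none of its limits contains a properly embedded triangle, and \emph{thick} if its dimension is at least $3$. The words strictly convex, smooth and ellipsoidal refer to the projectivisation.

\begin{fait}[Benz\'ecri \cite{Bz}, see also \cite{Ben03}]\label{benzecri}
The linear group acts properly and cocompactly on the space of pointed open cones of a given vector space. A hyperbolic cone is strictly convex with $\mathcal C^1$ boundary. If the boundary of $\PR(E)$ has, at some point, a second-order expansion with positive-definite Hessian, then $E$ has an ellipsoidal limit.
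\end{fait}

\begin{lemma}\label{recentre}
Let $K_n\to K$ be open cones of one vector space, let $p\in K$, and let $\iota_n$ be linear maps into $V$ with $\iota_n^{-1}(C)=K_n$ and $\iota_n(p)\in\Cc$. Up to extraction, there are $g_n\in G$ such that $g_n\iota_n(p)$ converges in $C$. For any such $g_n$, a subsequence of $g_n\iota_n$ converges to an injective map $\iota$ with $\iota^{-1}(C)=K$.
\end{lemma}

\begin{proof}
The $g_n$ exist by cocompactness. For $u$ in a fixed neighbourhood of $0$ and $n$ large, we have $-\iota_np\leq\iota_nu\leq\iota_np$, so $g_n\iota_n$ is bounded. A limit $\iota$ sends $\ov K$ into $\ov C$ and $p$ into $C$, hence $K$ into $C$. A point of $\iota^{-1}(C)$ is in $K_n$ for large $n$, so this open set lies in $\ov K$, hence in $K$.
\end{proof}

In particular, the frames of $k$-simplices form a closed subset of the set of $(k+1)$-tuples with sum in $C$, on which $G$ acts cocompactly. The next two lemmas describe what one sees on approaching a boundary point.

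\begin{lemma}\label{zoomface}
Let $x,w_1,\dots,w_m$ be ideal points with $x+\sum_jw_j\in C$ and $x+\sum_{j\neq k}w_j\notin C$ for all $k$. Let $E$ be $F(x)$ or $\R_+x$, and let $t_{j,n}>0$ tend to $0$. Up to extraction and modulo $G$, the maps $\iota_n(u,s)=u+\sum_js_jt_{j,n}w_j$ converge to an isomorphism from $E\oplus\R_+^m$ onto a section.
\end{lemma}

\begin{proof}
There are $f_j\in N(x)$ with $f_j(w_k)=\delta_{jk}$, so $\iota_n$ is injective on $\Span E\oplus\R^m$. The cone $\iota_n^{-1}(C)$ contains $E\oplus\R_+^m$. Any limit $(u,s)$ of points of these cones satisfies $u\in\ov E$ and $s_j\geq0$. Hence Lemma~\ref{recentre} applies. The image is generated by ideal points, so it lies in $\Cc$.
\end{proof}

\begin{lemma}\label{zoomtangent}
Let $x,s\in\partial C$ with $x+s\in C$. Let $t_n\to0$ be positive, and let $g_n$ be linear automorphisms of $C$ such that $t_ng_nx\to x'$ and $g_ns\to s'$, with $x'+s'\in C$. Up to extraction, $t_ng_n$ converges to a linear map $T$. The cone $E=T(C)$ satisfies $x'\in E\subset F(x')$, and $\varphi\mapsto\varphi\circ T$ identifies $\ov{E^*}$ with $N(s)$.

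Moreover, let $s_n\in\partial C$ be such that $g_ns_n\to s''$ with $x'+s''\in C$, and such that each element of $N(s)$ is a limit of elements of $N(s_n)$. Then each point of $\partial E$ is killed by a non-zero element of $N(s'')$.
\end{lemma}

\begin{proof}
The maps $T_n=t_ng_n$ preserve $C$ and are bounded at the interior point $x+s$, so they are bounded. We have $Ts=0$ and $Tx=x'$, whence $x'\in E\subset F(x')$, and $\varphi\circ T\in N(s)$ for $\varphi\in\ov{E^*}$.

Let $f\in N(s)$ be the limit of $f_n\in N(s_n)$. The functional $f_n\circ T_n^{-1}\in\ov{C^*}$ vanishes at $g_ns_n$ and takes the value $f_n(x)$ at $T_nx$. Since $x'+s''\in C$, it subconverges to some $h\in N(s'')$, with $h\circ T=f$. The case $s_n=s$ shows that $\ov{E^*}\to N(s)$ is onto. The general case shows that each element of $\ov{E^*}$ extends to an element of $N(s'')$.
\end{proof}

\subsection{Centralisers and stabilisers of faces}

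We say that a subgroup of $\Gamma$ \emph{covers} a set $D\subset C$ if $D$ lies in a bounded neighbourhood of one of its orbits. This property passes to finite-index subgroups. If the subgroup is abelian, then each of its elements has bounded displacement on $D$, so
\begin{equation}\label{abelian}
\text{an abelian group which covers $D$ preserves every face meeting $\ov D$.}
\end{equation}
The following uses a classical pigeonhole argument.

\begin{lemma}\label{stab}
If $\gamma\in\Gamma$ has bounded displacement on $D\subset\Cc$, then its centraliser covers $D$. If $\Gamma$ does not contain $\FZ$, then centralisers of non-trivial elements and stabilisers of ideal faces are virtually abelian.
\end{lemma}

\begin{proof}
For $p\in\Cc$ choose $\gamma_p\in\Gamma$ with $\gamma_p^{-1}[p]$ in a fixed compact set. For $p\in D$, the elements $\gamma_p^{-1}\gamma\gamma_p$ lie in a finite set. So the $\gamma_p$ lie in finitely many right cosets of the centraliser, which proves the first claim.

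By the Tits alternative, a subgroup of $\Gamma$ without $\mathrm F_2$ is virtually solvable. By the Lie--Kolchin theorem and Fact~\ref{DGKfact}, it is then virtually abelian. If a non-trivial element centralises a copy of $\mathrm F_2$, then together they generate $\FZ$; this settles the case of centralisers. Finally, suppose that $\gamma_1,\gamma_2$ generate $\mathrm F_2$ and preserve an ideal face $F(x)$. They have bounded displacement on a ray $\{x+to:0<t\leq 1\}$, where $o\in\Cc$. Hence there are $p,q$ on this ray with $\gamma_p\neq\gamma_q$ and $\gamma_p^{-1}\gamma_i\gamma_p=\gamma_q^{-1}\gamma_i\gamma_q$ for $i=1,2$. Then $\gamma_p\gamma_q^{-1}$ centralises $\mathrm F_2$.
\end{proof}

\section{The induction hypothesis and its consequences}\label{s:induction}

For $s\geq2$, consider the following property $(P_s)$.
\begin{itemize}
\item[(i)] The maximal $k$-simplices with $k\geq s$ form a locally finite family.
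\item[(ii)] If $\Delta$ is one of them, then any point of $\ov C$ killed by at least $s-1$ of its dual functionals lies in $\ov\Delta$.
\end{itemize}
It is vacuous for $s\geq\dim V$. \textbf{In Sections~\ref{s:induction} to~\ref{s:lattice} we fix $r\geq2$, and we assume that $(P_{r+1})$ holds and that $\Gamma$ does not contain $\FZ$.}

Maximal $k$-simplices with $k>r$ are called \emph{large}. There are countably many of them. If $\Delta$ is large and a face $F$ meets $\ov\Delta$, then by (ii)
\begin{equation}\label{full}
c_\Delta(F)\geq r\ \Longrightarrow\ \ov F\subset\ov\Delta.
\end{equation}
In particular the vertices of $\Delta$ are extremal. If $\Delta$ contains an $r$-simplex, then by \eqref{chain} and \eqref{full} it is the sum of the faces of the vertices of that simplex. So an $r$-simplex lies in at most one large simplex. By (i), the group $\Gamma_\Delta$ of elements of $\Gamma$ fixing each vertex of $\PR(\Delta)$ acts cocompactly on $\PR(\Delta)$.

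\subsection{Sets which stay close to large simplices}

Let $\cT$ be the set of frames of $(r+1)$-simplices.

\begin{lemma}\label{trap}
The set $\cT$ has a $G$-invariant open neighbourhood $\cN\subset V^{r+2}$ with the following property. For any connected $D\subset\cN$ there is a large simplex $\Delta$ such that the sum of each tuple of $D$ is within distance $1$ of $\Delta$, and each frame of $D\cap\cT$ lies in $\ov\Delta$.
\end{lemma}

\begin{proof}
The group $G$ acts properly on the set of tuples with sum in $C$, so it preserves a metric there. The sets $\cT_\Delta$ of frames of $\cT$ lying in $\ov\Delta$, for $\Delta$ large, form a locally finite partition of $\cT$ into closed sets. Let $\cN_\Delta$ consist of the tuples which are strictly closer to $\cT_\Delta$ than to $\cT\smallsetminus\cT_\Delta$, and whose sum is at distance less than $1$ from $\Delta$. These sets are open and disjoint, and we let $\cN$ be their union.
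\end{proof}

\begin{defi}
A cone $E\subset\partial C$ is a \emph{base}, with \emph{apices} $w_1,\dots,w_{r-1}$, if $E\oplus\R_+w_1\oplus\dots\oplus\R_+w_{r-1}$ is a section.
\end{defi}

A base satisfies $\ov E=\ov C\cap\Span E$. By Lemma~\ref{recentre}, any limit of a base is isomorphic to a base.

\begin{lemma}\label{nonhyp}
Let $E$ be a base of dimension at least $2$ which is not hyperbolic. Then there is a large simplex $\Delta$ such that the face containing $E$ and the faces of the apices all meet $\ov\Delta$, and satisfy $c_\Delta\geq r-1$.
\end{lemma}

\begin{proof}
Choose linear isomorphisms $u_n$ such that $u_n^{-1}E$ converges to a cone containing a properly embedded triangle, with vertices $a,b,c$. For any positive numbers $t_{j,n}$, the tuples $(u_na,u_nb,u_nc,(t_{j,n}w_j)_j)$ subconverge modulo $G$ to an element of $\cT$, by Lemma~\ref{recentre}. So for $n$ large enough, the tuple lies in $\cN$ for every choice of the $t_j$. Fix such an $n$, with $x=u_n(a+b+c)\in E$. By Lemma~\ref{trap}, the $(r-1)$-simplex with frame $(x,w_1,\dots,w_{r-1})$ is within distance $1$ of one large simplex. We conclude by \eqref{chain}.
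\end{proof}

\subsection{Producing hyperbolic bases}

\begin{lemma}\label{unipotent}
Let $\Delta$ be large, and let $F\not\subset\ov\Delta$ be a face which meets $\ov\Delta$, with $c_\Delta(F)\geq r-1$. Then $F$ is not strictly convex, and there is a thick hyperbolic base of dimension $\dim F$.
\end{lemma}

\begin{proof}
By \eqref{full} we have $c_\Delta(F)=r-1$, and every face in $\partial F$ which meets $\ov\Delta$ lies in $\ov\Delta$. Let $w_1,\dots,w_{r-1}$ be the vertices of $\Delta$ outside $\ov F$, and let $x\in F$ be the sum of the others. There are at least three of the latter, so $F$ is thick and not strictly convex. By Lemma~\ref{zoomface}, $F$ is isomorphic to a base. We look for a hyperbolic limit of $F$.

\emph{The group $\Gamma_\Delta$ acts faithfully on $\PR(F)$.} Otherwise a non-trivial element has bounded displacement on $D=F+\sum_j\R_+w_j\supset\Delta$. By Lemma~\ref{stab} an abelian group covers $D$, and by \eqref{abelian} it preserves $\Delta$. So $D$ lies in a bounded neighbourhood of $\Delta$. Every face in $\partial F$ then meets $\ov\Delta$, so $F\subset\ov\Delta$, a contradiction.

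Elements of $\Gamma_\Delta$ which bring the points $x+t\sum_j w_j$, for $t\to0$, back to a compact subset of $\PR(\Delta)$ keep $[x]$ in a compact subset of $\PR(F)$. So the automorphism group of $\PR(F)$ is not discrete. Hence there is a traceless endomorphism $\xi\neq0$ of $\Span F$ such that $\exp(\R\xi)$ preserves $F$.

\emph{There is no $M$ with $-Mp\leq\xi p\leq Mp$ for all $p\in F$.} Otherwise each extremal ray of $\ov F$ is an eigenray of $\xi$. Then $\ov F$ is the direct sum of its intersections with the eigenspaces, which are at least two closed faces. The vertices of $\Delta$ in $\ov F$ are distributed among them and have sum $x\in F$. So the relative interior of each summand meets $\ov\Delta$, and again $F\subset\ov\Delta$.

Take $p_n\in F$ along which the best constant $M$ tends to infinity, and normalise the pointed cones $(F,p_n)$ so that they converge to some $F_\infty$. The corresponding conjugates of $\xi$ are unbounded and have fixed eigenvalues. After division by their norms, they subconverge to a non-zero nilpotent endomorphism. Thus $F_\infty$ is invariant under a non-trivial unipotent one-parameter group. By the same normalisation, so is every limit $F'$ of $F_\infty$.

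Realise $F'$ as a base, and suppose that it contains a properly embedded triangle. By Lemma~\ref{trap}, the images of this triangle under the unipotent group lie in the closure of a single large simplex. They therefore span an invariant subspace which meets $\ov{F'}$ in a polyhedral cone. A unipotent one-parameter group acts trivially on such a cone, so it fixes a point of $F'$. It is then bounded, a contradiction. Hence $F_\infty$ is hyperbolic.
\end{proof}

\begin{cor}\label{nonpoly}
If a base $E$ is not polyhedral, then there is a thick hyperbolic base of dimension at least $\dim E$.
\end{cor}

\begin{proof}
If $E$ is not hyperbolic, apply Lemma~\ref{nonhyp}. The face containing $E$ is not in $\ov\Delta$, since $\ov E=\ov C\cap\Span E$ is not polyhedral. Now apply Lemma~\ref{unipotent}.
\end{proof}

\subsection{Closed families of maximal simplices}

A family of frames of \emph{maximal} $k$-simplices, for some $k\geq r$, is called \emph{admissible} if it is closed in the set of all frames, and invariant under $G$ and under positive rescalings of the vertices.

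\begin{lemma}\label{frames}
Let $\cS$ be admissible and let $(v_0,\dots,v_k)\in\cS$.
\begin{enumerate}
\item The dual functionals $f_i$ are unique, they depend continuously on the frame, and $\sum_if_i\in C^*$.
\item Let $I\subset\{0,\dots,k\}$ be non-empty and proper. There are $(v'_i)\in\cS$ and a cone $E\ni\sum_{i\in I}v_i'$ such that $E\oplus\bigoplus_{j\notin I}\R_+v'_j$ is a section and $\dim E\geq\dim\big(\ov C\cap\bigcap_{j\notin I}\Ker f_j\big)$.
\item A point of $\ov C$ killed by all the $f_j$ with $j\neq i$ is a multiple of $v_i$. In particular $v_i$ is extremal.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiply the $v_i$ with $i\in I$ by $t_n\to0$, and apply $g_n\in G$ so that the frames converge to some $(v_i')\in\cS$. Lemma~\ref{zoomtangent}, with $x=\sum_{i\in I}v_i$ and $s_n=s=\sum_{j\notin I}v_j$, and Observation~\ref{proper} give a section
\begin{equation}\label{join}
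E\oplus\bigoplus_{j\notin I}\R_+v_j',\qquad\text{with }\ \sum_{i\in I}v_i'\in E\ \text{ and }\ \dim E=\dim N\Big(\sum_{j\notin I}v_j\Big).
\end{equation}
If $I=\{i\}$, then $\dim E=1$: otherwise a $2$-dimensional slice of $E$ through $v_i'$ would give a larger simplex. This proves that $f_i$ is unique. Continuity follows, since $f_i(\sum_jv_j)=1$ makes $f_i$ locally bounded.

Suppose that all the $f_i$ kill some non-zero $x\in\ov C$. Set $w_i=v_i$ for $i<r$, and $w_r=v_r+\dots+v_k$. By Lemma~\ref{zoomface}, the tuple $(x,t_0w_0,\dots,t_rw_r)$ lies in $\cN$ whenever all $t_i$ are in $(0,\epsilon)$, for some $\epsilon>0$. By Lemma~\ref{trap}, all the faces $F(x+\sum_{i\in J}w_i)$ meet the closure of one large simplex $\Delta$. By \eqref{chain} and \eqref{full}, $\ov\Delta$ contains each $\ov{F(x+w_i)}$, hence $x$ and the $w_i$. If $k=r$ this contradicts maximality. If $k>r$, then $\Delta$ is our simplex, and $x=0$. This proves 1.

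For 2, let $m$ be the dimension on the right-hand side. Multiply the $v_i$ with $i\in I$ by $1/t_n$ and recentre, with limit $(v_i'')\in\cS$. By 1, the dual functionals converge to those of the limit. So Lemma~\ref{zoomtangent} applies in the cone $C^*$, to $x=\sum_{i\in I}f_i$ and $s=\sum_{j\notin I}f_j$. It shows that the face of $\sum_{i\in I}f_i''$ has dimension at least $m$. This face lies in $N(\sum_{j\notin I}v_j'')$, and \eqref{join} for the frame $(v_i'')$ gives 2. Finally, 3 is the case $I=\{i\}$, where $\dim E=1$.
\end{proof}

\section{Bouquets of maximal dimension}\label{s:bouquets}

The aim of Sections~\ref{s:bouquets} to~\ref{s:lattice} is the following.

\begin{prop}\label{lattice}
If there is a thick hyperbolic base, then $\Gamma$ has a subgroup isomorphic to a uniform lattice of an adjoint simple Lie group with restricted root system $A_r$.
\end{prop}

We assume in these three sections that such a base exists.

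\subsection{The space of marked bouquets}

\begin{defi}
A \emph{bouquet} is a section $\Sigma=E_1+\dots+E_r$, where the \emph{petals} $E_k$ are hyperbolic cones with a common boundary ray, and their spans $U_k$ are independent modulo the span of this ray. A \emph{marking} is a choice of a vector $\eta$ on this ray, and of vectors $y_k\in\partial E_k\smallsetminus\R\eta$.
\end{defi}

For example, in the cone of positive-definite symmetric matrices $(a_{ij})_{0\leq i,j\leq r}$, the equations $a_{ij}=0$ for $1\leq i<j$ define a bouquet.

Let $b$ be a marked bouquet. Let $\varphi_k$ be the linear form on $U_k$ tangent to $E_k$ at $\eta$, with $\varphi_k(y_k)=1$. We set
\[Y_k(b)=\{z_k\in\partial E_k:\varphi_k(z_k)=1\},\qquad Y(b)=Y_1(b)\times\dots\times Y_r(b).\]
The set $Y_k$ is homeomorphic to $\R^{\dim E_k-2}$, and its unbounded sequences tend projectively to $\eta$. If $E_k$ is thick, then any non-empty open subset of $Y_k$ spans $U_k$, and the corresponding tangent forms span $U_k^*$.

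The points of $\Sigma$ are the $t\eta+\sum_ks_kz_k$ with $t,s_k>0$ and $z\in Y$. The forms tangent to the petals at the $z_k$ and equal to $1$ at $\eta$ glue to a supporting form of $\Sigma$. So $(\eta,z_1,\dots,z_r)$ is a frame, and each petal is a base. Conversely, a hyperbolic base $E_1$ with apices $w_2,\dots,w_r$ is a petal of a bouquet: take $\eta\in\partial E_1\smallsetminus\{0\}$ and $E_k=\R_+\eta+\R_+w_k$.

Let $m\geq3$ be the largest dimension of a hyperbolic base. \emph{Among the bouquets with $\dim E_1=m$, choose one of largest dimension.} Consider a sequence of its markings. Apply Fact~\ref{benzecri} to each pointed petal $(E_k,\eta+y_k)$; the limits of $\eta$ and $y_k$ are independent, being boundary vectors whose sum is interior. By Lemma~\ref{recentre}, the sequence subconverges modulo $G$ to a marked bouquet, in the sense that the vectors $\eta,y_k$ and the spaces $U_k$ converge.

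Let $\cY$ be the set of all these limits. It is invariant under changes of marking, $G$ acts cocompactly on it, and the map $b\mapsto\eta+\sum_ky_k\in C$ is proper.

\begin{lemma}\label{maximal}
The frames $(\eta,y_1,\dots,y_r)$ of the elements of $\cY$ form an admissible family.
\end{lemma}

\begin{proof}
Only maximality needs a proof. Suppose that such a frame lies in $\ov\Delta$, with $\Delta$ large. The face $F=F(\eta+y_1)$ satisfies $c_\Delta(F)\geq r-1$. It contains the thick strictly convex base $E_1$, so $F\not\subset\ov\Delta$. By Lemma~\ref{unipotent} we have $\dim F\leq m$, hence $F=E_1$. But by the same lemma $F$ is not strictly convex.
\end{proof}

So Lemma~\ref{frames} applies. For $z\in Y(b)$, we denote by $f_z,\varphi_1,\dots,\varphi_r$ the dual functionals of $(\eta,z_1,\dots,z_r)$, and we set $f_b=f_y$. The functional $\varphi_k$ vanishes at $\eta+z_l\in E_l$, hence on $U_l$, for $l\neq k$. By uniqueness it does not depend on $z$, and it extends the form $\varphi_k$ defined above. The restriction of $f_z$ to $U_k$ is the tangent form at $z_k$. These restrictions, together with that of $\varphi_k$, give all the boundary rays of $E_k^*$.

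\subsection{Petals cannot be enlarged}

\begin{lemma}\label{growth}
Let $b\in\cY$ and $1\leq j\leq r$. For a dense set of $(z_k)_{k\neq j}\in\prod_{k\neq j}Y_k$, restriction to $U_j$ is a linear isomorphism from $N(\sum_{k\neq j}z_k)$ onto $\ov{E_j^*}$.
\end{lemma}

\begin{proof}
Restriction is always onto, so we only have to bound the dimension. Set $x=\eta+y_j$ and $s=\sum_{k\neq j}z_k$. The compact set $\{f\in N(s):f(x)=1\}$ depends upper semicontinuously on $(z_k)_{k\neq j}$. By Fort's theorem \cite{Fort}, it has a dense set of points of continuity. Change the marking so that $(y_k)_{k\neq j}$ is one of them, and let $s=\sum_{k\neq j}y_k$.

Multiply $\eta$ and $y_j$ by $t_n\to0$, and apply $g_n\in G$ so that the marked bouquets converge to some $b'$. Let $T$ and $E$ be given by Lemma~\ref{zoomtangent}, so that $\dim E=\dim N(s)$. Since $\varphi_j\in N(s)$ kills $\eta$, we have $\eta'=T\eta\in\partial E$.

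For $k\neq j$, any $z_k'\in Y_k(b')$ is a limit of points $g_nz_{k,n}$ with $z_{k,n}\in Y_k(b)$. Then $f_b(z_{k,n})/t_n\to f_{b'}(z'_k)$, so $z_{k,n}\to y_k$ by strict convexity. Our choice of $s$ allows us to use the second part of Lemma~\ref{zoomtangent}, with $s_n=\sum_{k\neq j}z_{k,n}$. It shows that each point of $\partial E$ shares a supporting hyperplane with $\sum_{k\neq j}z_k'$, \emph{for every choice of the $z_k'$}.

Let $K$ be the sum of $E$ and of the $E_k'$ for $k\neq j$, formed in the direct sum of their spans with the copies of $\eta'$ identified. Its points are the $e+\sum_{k\neq j}s_kz'_k$ with $e\in E$ and $s_k>0$. They map into $C$, as $E\subset F(\eta'+y_j')$. On $\partial K$, either $e\in\partial E$, or some $s_k$ vanishes and the image is killed by $\varphi_k'$. In both cases the image is in $\partial C$. By Observation~\ref{proper}, $K$ embeds as a section. In particular $E$ is a base, with apices $(z_k')_{k\neq j}$ for any choice of these.

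If $j=1$, then $E$ is not polyhedral, since $\ov{E^*}$ maps onto $\ov{E_1^*}$. So $\dim E\leq m$ by Corollary~\ref{nonpoly}.

If $j\neq1$, then $E$ is hyperbolic. Otherwise, by Lemma~\ref{nonhyp}, each of the uncountably many extremal points $z_1'\in Y_1(b')$ would be a vertex of a large simplex. So $K$ is a bouquet whose first petal has dimension $m$, and $\dim E\leq\dim E_j$ by maximality.
\end{proof}

\begin{cor}\label{linear}
Let $b\in\cY$ and $1\leq j\leq r$.
\begin{enumerate}
\item For any $(z_k)_{k\neq j}$, there is a linear map $\ell:U_j^*\to V^*$ with $\ell(\varphi_j|_{U_j})=\varphi_j$, and $\ell(f_z|_{U_j})=f_z$ for all $z_j\in Y_j$.
\item Let $w\in\ov C$ satisfy $\varphi_k(w)=\delta_{jk}$ for all $k$, and $w+\sum_{k\neq j}z_k\in\partial C$ for all $z\in Y$. Then $w\in Y_j$.
\end{enumerate}
\end{cor}

\begin{proof}
The first claim holds on the dense set of Lemma~\ref{growth}, hence everywhere by continuity. For the second, take $(z_k)_{k\neq j}$ in that dense set. Some extremal ray of $N(\sum_{k\neq j}z_k)$ kills $w$. It is not that of $\varphi_j$, so $f_z(w)=0$ for some $z_j$. Then $w=z_j$ by Lemma~\ref{frames}.3.
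\end{proof}

\section{Nearby bouquets have the same supporting hyperplanes}\label{s:constancy}

Bouquets need not be isolated, as the example of symmetric matrices shows. We prove that their families of supporting hyperplanes are.

\begin{prop}\label{constancy}
Any $b\in\cY$ has a neighbourhood such that, for $b_1,b_2$ in it, $f_{b_1}$ is a positive multiple of the functional $f_w$ of $b_2$ for some $w\in Y(b_2)$. Moreover $w$ tends to $(y_1,\dots,y_r)$ as $b_1,b_2\to b$.
\end{prop}

We first give a criterion for two sequences to stay at bounded distance.

\begin{lemma}\label{compare}
Let $c_n,c'_n\in\cY$, with $c_n\to c$. Denote by $\varphi_{l,n}$ the functionals of $c_n$, and by $(\eta_n',y'_{k,n})$ the marking of $c_n'$. Suppose that
\[f_{c_n}(\eta'_n)\to1,\qquad\varphi_{l,n}(\eta_n')\to0,\qquad\varphi_{l,n}(y'_{k,n})\to\delta_{kl},\]
and that $f_{c_n}(y'_{k,n})$ is bounded. Then $c_n'$ subconverges to some $c'\in\cY$ which has the same $\eta$ and the same $\varphi_1,\dots,\varphi_r$ as $c$.
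\end{lemma}

\begin{proof}
As $f_c+\sum_l\varphi_l\in C^*$, the vectors $\eta_n'$ and $y'_{k,n}$ are bounded. By Lemma~\ref{frames}.3 we have $\eta_n'\to\eta$. Up to extraction, $y'_{k,n}\to w_k\in\ov C$ with $\varphi_l(w_k)=\delta_{kl}$.

We claim that $\eta+\sum_kw_k\in C$. In the marking of $c$, multiply $\eta$ by $M_n\to\infty$, and recentre by $g_n\in G$. The values of the dual functionals on $w_k$ are now $f_c(w_k)/M_n$ and $\delta_{kl}$. By Lemma~\ref{frames} again, $g_nw_k$ has the same limit as $g_ny_k$. So $M_n\eta+\sum_kw_k\in C$ for large $n$, which proves the claim.

By properness, $c_n'$ subconverges to some $c'$. Its functionals $\varphi_l'$ are the $\varphi_l$, by uniqueness.
\end{proof}

For $b\in\cY$ and $z,z'\in Y(b)$, set $\beta(z,z')=\sum_kf_z(z_k')\geq 0$. This vanishes only if $z=z'$. The set of pairs $(b,z')$ with $\beta(y,z')\leq1$ is compact modulo $G$. Using the marking $(\tau\eta,z)$, which divides $\beta$ by $\tau$, we obtain a constant $\kappa\geq1$, independent of $b$ and $\tau>0$, such that
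\begin{equation}\label{engulf}
\beta(z,z')\leq\tau\ \text{ and }\ \beta(z,z'')\leq\tau\ \Longrightarrow\ \beta(z',z'')\leq\kappa\tau.
\end{equation}

Given a second element $b'\in\cY$, and $z\in Y(b)$ with $f_z(\eta')>0$, we set
\[\rho_k(z)=\min_{w_k\in Y_k(b')}f_z(w_k),\qquad\rho(z)=\sum_k\rho_k(z).\]
Unbounded sequences of $Y_k(b')$ tend projectively to $\eta'$. So the minima are attained, the minimisers are locally bounded, and $\rho_k$ is continuous in $(b,b',z)$. If $\rho(z)=0$ and $w$ is the minimiser, then $f_z$ is a positive multiple of the functional $f_w$ of $b'$, by uniqueness of dual functionals.

\begin{proof}[Proof of Proposition~\ref{constancy}]
The last claim follows from the local boundedness of the minimisers. Suppose that the first one fails. Then there are $b_n,b'_n\to b$ whose function $\rho_n$ is positive at the marked point $y^n\in Y(b_n)$.

\emph{Step 1: choice of a point and of a scale.} On the compact set $O_n=\{z\in Y(b_n):\beta(y^n,z)\leq1\}$, the maximum of $\rho_n$ tends to $0$. Choose $R_n\to\infty$ with $R_n\max_{O_n}\rho_n\to0$. Let $z^n$ maximise $\rho_n$ on
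\[A_n=\{z\in O_n:\beta(z,y^n)\leq R_n\rho_n(z)\}\ni y^n,\]
and set $t_n=\rho_n(z^n)>0$. Then $t_n\to0$ and $z^n\to y$. We claim that, for $n$ large,
\begin{equation}\label{select}
\beta(z^n,z)\leq R_nt_n\ \Longrightarrow\ \rho_n(z)\leq\kappa t_n.
\end{equation}
Indeed, by \eqref{engulf} both $\beta(y^n,z)$ and $\beta(z,y^n)$ are at most $\kappa R_nt_n\leq1$. So $\rho_n(z)>\kappa t_n$ would give $z\in A_n$, contradicting the choice of $z^n$.

\emph{Step 2: rescaling all the petals.} Let $w^n\in Y(b'_n)$ be a minimiser for $\rho_n(z^n)$; it tends to $y$. Mark the two bouquets by $(t_n\eta_n,z^n)$ and $(t_n\eta_n',w^n)$. This divides $\beta$ and $\rho_n$ by $t_n$. Apply to both the same element of $G$, so that the first one converges. The hypotheses of Lemma~\ref{compare} hold. In the limit we obtain $c,c'\in\cY$ with the same $\eta$ and the same $\varphi_k$. Their function $\rho$ equals $1$ at the marked point, and by \eqref{select} it is at most $\kappa$ on all of $Y(c)$.

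\emph{Step 3: merging all the petals but one.} Choose $j$ such that $\rho_j$ is positive at the marked point. In the markings of $c$ and $c'$, multiply $y_k$ and $y_k'$ by $\epsilon\to0$, for all $k\neq j$. This multiplies $\rho_k$ by $\epsilon$ for $k\neq j$, and leaves $\rho_j$ unchanged. Recentre and use Lemma~\ref{compare} again. We obtain a new pair, still denoted by $c,c'$, with the same $\eta$ and $\varphi_k$. Now $\rho_k$ vanishes identically for $k\neq j$, and $\rho_j$ does not.

By Lemma~\ref{frames}.3, the vanishing of $\rho_k$ means that $Y_k(c)\subset Y_k(c')$. So $w+\sum_{k\neq j}z_k\in\partial C$ for all $w\in Y_j(c')$ and $z\in Y(c)$. Corollary~\ref{linear}.2 gives $Y_j(c')\subset Y_j(c)$, hence $U'_j\subset U_j$. These spaces have the same dimension, so the $j$-th petals coincide. Then $\rho_j$ vanishes identically, a contradiction.
\end{proof}

\section{Construction of a lattice}\label{s:lattice}

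A \emph{subfamily} is a non-empty closed subset of $\cY$, invariant under $G$ and under changes of marking. Consider a locally constant $G$-equivariant map defined on a subfamily. A compact set meets only finitely many fibres, so the stabiliser of a value acts cocompactly on the corresponding fibre. This fibre contains all the markings of any of its bouquets, as they form a connected set. Hence the stabiliser covers these bouquets.

\subsection{All petals are thick}

\begin{lemma}\label{noface}
A subgroup of $\Gamma$ which covers a bouquet of $\cY$ preserves no ideal face. Hence there is no locally constant equivariant map from a subfamily to the set of ideal faces.
\end{lemma}

\begin{proof}
Otherwise, by Lemma~\ref{stab}, an abelian group covers the bouquet $\Sigma$. By \eqref{abelian} it fixes the extremal rays of $\eta,y_1,\dots,y_r$, so it preserves the simplex $S$ that they generate. Then $\Sigma$ lies in a bounded neighbourhood of $S$, and all the extremal points $z_1\in Y_1$ belong to $\ov S$. This is absurd since $E_1$ is thick.
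\end{proof}

\begin{lemma}\label{thick}
The space $W(b)=\Span\{f_z:z\in Y(b)\}\subset V^*$ is a locally constant function of $b\in\cY$. It meets $C^*$, and all the petals are thick.
\end{lemma}

\begin{proof}
Apply Corollary~\ref{linear}.1 to one coordinate at a time. This shows that $W(b)$ is already spanned by the $f_z$ with $z$ in any neighbourhood of $y$. So $W$ is locally constant by Proposition~\ref{constancy}. The common zeros of $W(b)$ in $\ov C$ form either $\{0\}$ or the closure of an ideal face, and Lemma~\ref{noface} excludes the latter. So $W(b)$ meets $C^*$. If $E_k$ were not thick, then $y_k$ would be a common zero.
\end{proof}

\subsection{Ellipsoidal petals}

\begin{lemma}\label{ellipsoid}
There is a subfamily in which all the petals are ellipsoidal.
\end{lemma}

\begin{proof}
Fix $j$ and a subfamily. Its elements whose $j$-th petal is ellipsoidal form a closed invariant subset, so by induction on $j$ it suffices to show that this subset is non-empty. Every point of $E_j$ is of the form $\eta+y_j$ for some marking. So it suffices to find an element whose petal $E_j$ has an ellipsoidal limit.

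By Lemma~\ref{noface}, applied to $\ov C\cap\Ker\varphi_j$, the ray $\R_+\varphi_j$ is not locally constant. So there are $b,b'$ in the subfamily, arbitrarily close to some $b_0$, such that $\varphi_j$ and $\varphi_j'$ are not proportional. For $z\in Y(b)$ near $y$, Proposition~\ref{constancy} gives $w\in Y(b')$ with $f'_w\in\R_+f_z$. Let $\ell$ be the map of Corollary~\ref{linear}.1 for $b'$, the index $j$ and $(w_k)_{k\neq j}$. Composing it with restrictions, we get linear maps
\[M_k:(U_j')^*\to U_k^*\qquad(1\leq k\leq r)\]
which send $\ov{E_j'^*}$ into $\ov{E_k^*}$. They send $\theta'=f_w'|_{U_j'}$ to a positive multiple of $\theta_k=f_z|_{U_k}$. By Proposition~\ref{constancy} again, they send a neighbourhood $O$ of $\theta'$ in $\partial E_j'^*$ into $\partial E_k^*$.

\emph{Each $M_k$ is injective or has image $\R\theta_k$.} If an interior point is sent to the boundary, the second case holds by strict convexity of $E_k^*$. Otherwise, let $u\in\Ker M_k$. For $\theta\in O$ the line $\theta+\R u$ misses $E_j'^*$, so $u$ vanishes at the point of $\partial E'_j$ where $\theta$ is tangent. These points span $U_j'$, so $u=0$.

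The map $M_j$ would be the identity if $b=b'$. It is therefore invertible when $b,b'$ are close to $b_0$ and $z$ is close to $y$. It then identifies a neighbourhood of $\theta'$ in $\ov{E_j'^*}$ with a neighbourhood of its image in $\ov{E_j^*}$.

By uniqueness of dual functionals, there is $k\neq j$ such that $\varphi_j'$ does not vanish on $U_k$. So $\varphi'_j(z_k)>0$ for $z_k$ in a non-empty open subset of $Y_k(b)$ near $y_k$. For such $z_k$, the image of $M_k$ contains $\varphi_j'|_{U_k}\notin\R\theta_k$, so $M_k$ is injective. Thus $M=M_kM_j^{-1}$ is injective, sends $\theta_j$ to $\theta_k$, and sends a neighbourhood of $\theta_j$ in $\ov{E_j^*}$ into $\ov{E_k^*}$.

The point is that $z_j$ and $z_k$ can be chosen independently, each in an open set. By Alexandrov's theorem, choose $z_j$ such that the boundary of $\PR(E_j^*)$ has a second-order expansion at $\theta_j$. Choose $z_k$ such that $E_k^*$ lies in an ellipsoidal cone $Q$ with $\theta_k\in\partial Q$. Such points are dense: in an affine chart, any boundary point of a strictly convex body is a limit of the points farthest from a centre which recedes along the inner normal.

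The ellipsoidal cone $M^{-1}(Q)$ contains $E_j^*$ near $\theta_j$, and has $\theta_j$ on its boundary. So the Hessian at $\theta_j$ is positive-definite. By Fact~\ref{benzecri}, $E_j^*$ has an ellipsoidal limit, and by duality so does $E_j$.
\end{proof}

\subsection{Proof of Proposition~\ref{lattice}}

\emph{Step 1: an algebraic group.} The bouquets given by Lemma~\ref{ellipsoid} are isomorphic to a model $\Sigma_0$ with petals
\[\{(t,x_k,s)\in\R\times\R^{n_k}\times\R_+:ts>|x_k|^2\},\qquad\eta=(1,0,0),\qquad z_k(x_k)=(|x_k|^2,x_k,1),\]
where $n_k\geq1$. We mark it by $\eta$ and the $z_k(0)$. Set $\R^n=\prod_k\R^{n_k}$ and $A=\R_+^r$. The group $B=\R^n\rtimes A$ of affine maps $(x_k)\mapsto(a_kx_k+u_k)$ acts linearly on $\Sigma_0$, fixing $\eta$ and permuting the rays of the $z_k(x_k)$ accordingly. It is simply transitive on $\PR(\Sigma_0)$.

Let $\cI$ be the set of linear isomorphisms from $\Sigma_0$ onto the marked bouquets of the subfamily. The group $G$ acts cocompactly on the left, and $B$ acts on the right. For $\iota\in\cI$ and $x\in\R^n$, let $f_\iota(x)$ be the functional $f_{\iota z(x)}$. Then $f_{\iota\alpha}=f_\iota\circ\alpha$ for $\alpha\in B$. The tangent form at $z_k(x_k)$ is $(t,x',s)\mapsto t-2\langle x_k,x'\rangle+s|x_k|^2$. By Corollary~\ref{linear}.1, the map $f_\iota:\R^n\to V^*$ is therefore polynomial, of degree at most $2$ in each $x_k$.

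Let $X_\iota\subset\PR(V^*)$ be the Zariski closure of the image of $[f_\iota]$. It has dimension at most $n$. It is also the Zariski closure of the image of any neighbourhood of $0$, so it is locally constant in $\iota$ by Proposition~\ref{constancy}.

Consider the space of polynomials $P_\iota=\{x\mapsto f_\iota(x)(v):v\in V\}$. Its dimension is locally constant by Lemma~\ref{thick}, so it depends continuously on $\iota$. It is unchanged by $G$. Hence the $P_\iota$ form a compact $B$-invariant subset of a finite union of Grassmannians. This subset contains a fixed point $P_{\iota_0}$. Indeed, $B$ is connected and acts by real triangular matrices, each orbit of a triangular one-parameter group converges in the Grassmannian, and one argues by induction along a normal series.

Set $f=f_{\iota_0}$, $X=X_{\iota_0}$ and $W=\Span f(\R^n)$. Let $H\subset\PGL(W)$ and $\Gamma_0\subset\Gamma$ be the stabilisers of $X$, and let
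\[\cI_0=\{\iota\in\cI:P_\iota=P_{\iota_0},\ X_\iota=X\}.\]
This set is $B$-invariant, and the preimage of $\Gamma_0$ in $G$ acts cocompactly on it. In particular $\Gamma_0$ covers $\iota_0(\Sigma_0)$. For $\iota\in\cI_0$, the vectors $f_\iota(x)$ satisfy the same linear relations as the $f(x)$. So $f_\iota=h_\iota\circ f$ for a unique $h_\iota\in\GL(W)$. The map $\iota\mapsto[h_\iota]\in H$ is continuous and equivariant. The formula $\sigma(\alpha)=h_{\iota_0\alpha}$ defines a representation of $B$ with $\sigma(\alpha)f(x)=f(\alpha x)$, and
\begin{equation}\label{bounded}
\sigma(B)\subset\Gamma_0\cdot Q\quad\text{in $H$, for some compact set $Q\subset H$.}
\end{equation}

\emph{Step 2: a semisimple quotient.} Let $a_t\in A$ be the dilation $x\mapsto e^{-t}x$. As $t\to\infty$, the map $h_\iota\sigma(a_t)h_\iota^{-1}$ tends to the rank-one projector $u\mapsto u(\iota\eta)f_\iota(0)$. Let $H^0$ be the identity component of $H$; it has finite index. An $H^0$-invariant subspace which does not vanish at $\iota\eta$ contains $f_\iota(0)$, hence all the $f_\iota(x)$, so it is $W$. Therefore the sum $W_0$ of all proper $H^0$-invariant subspaces vanishes at $\iota\eta$ for all $\iota\in\cI_0$. The group $H$ acts on $W'=W/W_0$, and the image $L\subset\PGL(W')$ of $H^0$ is irreducible.

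The commutant of its Lie algebra $\mathfrak l$ is a division algebra which preserves the attracting line $\omega=[f(0)]$ of $\sigma(a_t)$, so it is $\R$. Hence $L$ is semisimple, closed and adjoint. No non-zero ideal of $\mathfrak l$ fixes $\omega$, for it would fix the spanning set of lines $L\omega$ and be abelian.

The smallest closed face containing all the $\iota\eta$, for $\iota\in\cI_0$, is $\Gamma_0$-invariant. By Lemma~\ref{noface} it is $\ov C$. So $W_0$ vanishes at some $o\in C$. By Lemma~\ref{thick} there is $\psi\in W\cap C^*$. If lifts $g_i\in G$ of elements of $\Gamma_0$ and their inverses are bounded on $W'$, then $\psi(g_i^{\pm1}o)$ is bounded, so $g_i^{\pm1}$ is bounded on $V$. Hence $\Gamma_0\to\PGL(W')$ is proper. As $\Gamma$ is torsion-free, the finite-index subgroup $\Gamma_1\subset\Gamma_0$ of elements acting through $H^0$ embeds as a discrete subgroup of $L$.

If $\alpha\to\infty$ in $B$, then the elements of $\Gamma_0$ which bring $\iota_0\alpha$ back to a compact set also tend to infinity. So $\sigma:B\to L$ is proper. It is injective, since $B$ has no non-trivial compact subgroup. We now regard $B$ as a subgroup of $L$.

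\emph{Step 3: $\Gamma_1$ is a uniform lattice.} Write $a_t=\exp(ta)$; the endomorphism $\ad a$ is diagonalisable over $\R$. The stabiliser $\mathfrak p\subset\mathfrak l$ of $\omega$ contains its non-negative eigenspaces, so $\mathfrak p$ is parabolic. In particular $\mathfrak l$ has no compact ideal. On the Lie algebra $\mathfrak n$ of $\R^n\subset B$ we have $\ad a=-1$. An element of $\mathfrak n\cap\mathfrak p$ kills $f(0)$ in $W'$, hence all the $f(x)$, so it is zero. As $\dim L\omega\leq\dim X\leq n$, we get $\mathfrak l=\mathfrak n\oplus\mathfrak p$.

The nilradical $\mathfrak u$ of $\mathfrak p$ is dual to $\mathfrak l/\mathfrak p$, so $\ad a=1$ on $\mathfrak u$. An eigenvector in $\mathfrak p$ with negative eigenvalue would therefore centralise $\mathfrak u$. But $\mathfrak u$ contains its centraliser, since $\mathfrak p$ contains no non-zero ideal of $\mathfrak l$. So $\ad a\geq0$ on $\mathfrak p$.

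We use Margulis's thickening argument. Let $O=\exp(O_{\mathfrak n})\exp(O_{\mathfrak p})$ be a small neighbourhood of the identity. We have $upa_t=ua_t\cdot(a_{-t}pa_t)$, and the last factor is bounded for $t\geq0$ and $p\in\exp(O_{\mathfrak p})$. By \eqref{bounded}, the sets $\Gamma_1Oa_t$ for $t\geq0$ lie in one compact subset of $\Gamma_1\backslash L$. By the mean ergodic theorem, the time averages of their indicator functions converge in $\mathrm L^2$ to an $(a_t)$-invariant function. This function has compact support and positive integral. By Mautner's lemma it is invariant under $\exp\mathfrak n$ and $\exp\mathfrak u$, which generate $L$. So it is a non-zero constant, and $\Gamma_1\backslash L$ is compact.

\emph{Step 4: the type of $L$.} Let $\hat A\supset A$ be a maximal split torus of $L$. Evaluation at $\iota_0\eta$ is an extremal weight vector of $W'^*$, since it spans the top eigenline of the transpose of $a_t$. The $L$-orbit of its line is a flag manifold, on which the lattice $\Gamma_1$ acts minimally. Taking limits of vectors $g\iota_0\eta/\psi(g\iota_0\eta)$, we see that each line of this orbit is spanned by evaluation at some $v\in\ov C$.

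For a line in the Weyl group orbit, this evaluation is an eigenvector of $A$. The dual functionals of the frame of $\iota_0$ are $f(0)$ and $\varphi_k=\lim_{x_k\to\infty} f(0,\dots,x_k,\dots,0)/|x_k|^2$. They are eigenvectors of $A$ in $W$, with the distinct characters $1,a_1^2,\dots,a_r^2$. So all but one of them kill $v$, and $v$ is a multiple of a vertex by Lemma~\ref{frames}.3. Thus there are at most $r+1$ extremal weights.

These weights span a space of dimension $\dim\hat A\geq r$, and their sum is zero. So $\dim\hat A=r$, and they are the vertices of an $r$-dimensional simplex. The Weyl group permutes them transitively, and its reflections act as transpositions. It is therefore the full symmetric group, and the restricted root system of $L$ is $A_r$. As $L$ has no compact factor, it is simple. \qed

\section{Proof of Theorem~\ref{main}}\label{s:proof}

\subsection{Simplices which are close along a half-space}

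We say that a simplex $\Delta$ is \emph{$r$-exposed} if any point of $\ov C$ killed by at least $r-1$ of its dual functionals lies in $\ov\Delta$. This is condition (ii) of $(P_r)$.

\begin{lemma}\label{stick}
Let $\cS$ be an admissible family of frames of $r$-exposed simplices. Let $S_n$ be $r$-simplices, and let $\Delta_n$ be simplices of $\cS$. Suppose that frames of $S_n$ and $\Delta_n$ converge to frames of $S$ and $\Delta$, with $S\subset\Delta$. Then $S_n\subset\Delta_n$ for large $n$.
\end{lemma}

\begin{proof}
Given a frame $(v_0,\dots,v_r)$, set $p(\lambda)=\sum_ie^{\lambda_i}v_i$ for $\lambda$ in the Euclidean space $\{\sum_i\lambda_i=0\}$. We first show that if $p(\lambda)$ is within distance $1$ of an $r$-exposed simplex $\Delta'$ for all $\lambda$ in a half-space $\mathcal H$, then the frame lies in $\ov{\Delta'}$.

Let $f_j$ be dual functionals of the frame. Let $u_a$ and $h_a$ be the vertices and dual functionals of $\Delta'$. The map $\pi=\sum_ah_a(\cdot)u_a$ preserves $\ov C$ and fixes $\Delta'$ pointwise. If $q\in\Delta'$ satisfies $q\leq p\leq e^2q$, then $q\leq\pi p\leq e^2q$, so $e^{-2}p\leq\pi p\leq e^2p$. Hence
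\[e^{-2}\leq\sum_if_j(\pi v_i)\,e^{\lambda_i-\lambda_j}\leq e^2\qquad\text{for all $j$ and all }\lambda\in\mathcal H.\]
The form $\lambda_i-\lambda_j$ is bounded above on $\mathcal H$ for at most one ordered pair $i\neq j$, which we call exceptional; it is then not bounded below. So $f_j(\pi v_i)=0$ for every non-exceptional pair $i\neq j$, and $f_j(\pi v_j)>0$ for all $j$.

For each $j$, choose $a(j)$ with $f_j(u_{a(j)})>0$ and $h_{a(j)}(v_j)>0$. Then $h_{a(j)}(v_i)=0$ for every non-exceptional pair $i\neq j$. The indices $a(j)$ are distinct, because $(i,j)$ and $(j,i)$ are not both exceptional. So each $v_i$ is killed by at least $r-1$ of the $h_a$, and lies in $\ov{\Delta'}$.

Now suppose that $S_n\not\subset\Delta_n$ along a subsequence. The functions $\delta_n(\lambda)=d(p_n(\lambda),\Delta_n)$ tend to $0$ uniformly on compact sets. By the above, each takes the value $1$. Let $\lambda^n$ be a point of smallest norm where it does so. Then $|\lambda^n|\to\infty$, and $\delta_n\leq1$ on the ball of radius $|\lambda^n|$.

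Rescale the two frames so that their sums are $p_n(\lambda^n)$ and a comparable nearest point of $\Delta_n$, and recentre by $G$. In the limit we obtain an $r$-simplex and a simplex of $\cS$ whose distance function is at most $1$ on a half-space, and equals $1$ at the origin. This contradicts the first part of the proof.
\end{proof}

\subsection{Condition 3 implies condition 2}

Assume condition 3, and assume $(P_{r+1})$ for some $r\geq2$. The real simple Lie algebras with restricted root system $A_r$ are $\mathfrak{sl}_{r+1}(\R)$, $\mathfrak{sl}_{r+1}(\mathbb C)$, $\mathfrak{sl}_{r+1}(\mathbb H)$ and, for $r=2$, $\mathfrak e_{6(-26)}$. By Proposition~\ref{lattice}, there is therefore no thick hyperbolic base. We deduce $(P_r)$ in four steps.

\emph{Large simplices are $r$-exposed.} The frames of the translates of a large simplex $\Delta$ form an admissible family, by local finiteness. Suppose that $\Delta$ is not $r$-exposed. Then $\ov C\cap\bigcap_{j\notin I}\Ker f_j$ has dimension greater than $|I|$, for some set $I$ which omits at least $r-1$ indices. This set is non-empty by Lemma~\ref{frames}.1. By Lemma~\ref{frames}.2, there are a translate $\Delta'$ and a face $F\not\subset\ov{\Delta'}$ which meets $\ov{\Delta'}$, with $c_{\Delta'}(F)\geq r-1$. Lemma~\ref{unipotent} then gives a thick hyperbolic base, a contradiction.

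\emph{The frames of maximal $r$-simplices form an admissible family.} Suppose that a sequence of them converges to a frame which lies in the closure of a large simplex $\Delta$. By Lemma~\ref{stick} with $\Delta_n=\Delta$, they eventually lie in $\ov\Delta$, which contradicts maximality.

\emph{Maximal $r$-simplices are $r$-exposed.} By Lemma~\ref{frames}, a failure can only occur for $|I|=2$. It then yields a frame $(v_i')$ of a maximal $r$-simplex, and a thick base $E\ni\sum_{i\in I}v_i'$ with apices $(v'_j)_{j\notin I}$. This base is not hyperbolic. By Lemma~\ref{nonhyp} and the first step, the face containing $E$ and the apices lie in the closure of one large simplex. So does the frame $(v_i')$, a contradiction.

\emph{Maximal $r$-simplices form a locally finite family.} Otherwise, frames of pairwise distinct ones $S_n$ converge to a frame of a maximal $r$-simplex $S$. Lemma~\ref{stick} with $\Delta_n=S$ gives $S_n=S$ for large $n$, a contradiction.

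So $(P_r)$ holds. By descending induction we obtain $(P_2)$, whose first part is condition 2.

\subsection{The remaining implications}

A locally finite family of properly embedded simplices is closed and discrete in the local Hausdorff topology. So condition 2 implies condition 1, by \cite[Th.\,1.7]{IZ}.

Assume condition 1. A subgroup of $\Gamma$ which is not virtually abelian is neither virtually cyclic nor parabolic, so it is acylindrically hyperbolic. It therefore has finite centre and uncountably many normal subgroups \cite{DGO,Osin}. The first property excludes $\FZ$. The second excludes lattices of simple Lie groups of higher rank, by Margulis's normal subgroup theorem \cite{Mar}. So condition 3 holds. \qed

\end{document}
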